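\documentclass[reqno]{amsart}

\usepackage{microtype}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\arxiv}[1]{\href{https://arxiv.org/abs/#1}{arXiv:#1}}

\title[Layer number and limit shape of grids]
  {Asymptotics for the layer number and the limit shape of integer grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

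\begin{abstract}
Grid peeling starts from the lattice points in a convex region and deletes the
vertices of their convex hull over and over.  Eppstein, Har-Peled, and Nivasch
conjectured that in the plane, as the grid is refined, this process converges
to the affine curve-shortening flow.  We prove the conjecture, together with
its analogue in every dimension $d\ge2$, for bounded and unbounded regions.
The limit is the affine normal flow, run at a speed that depends only on $d$.
In particular, the layer number of $\{1,\ldots,n\}^d$, which Yan showed to be
of order $n^{2d/(d+1)}$, is $(\lambda_d+o(1))n^{2d/(d+1)}$ for a constant
$\lambda_d$.  The numbers $\lambda_d$ lie between two positive absolute
constants.  The proof defines the speed by peeling a random lattice inside a
paraboloid.  A volume count of contact points then gives the upper bound, and
mixing on the space of lattices gives the lower bound with the same constant.
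\end{abstract}

\maketitle

\section{Introduction}

One step of convex-hull peeling deletes from a set $X\subset\R^d$ the extreme
points of its convex hull.  Write $P_i(X)$ for the convex hull of what is left
after $i$ steps.  The \emph{depth} $D(x;X)$ of a point $x\in\R^d$ is the
number of hulls $P_0(X),P_1(X),\ldots$ that contain $x$.  For finite $X$, the
largest depth is the \emph{layer number} $\tau(X)$, the number of steps after
which nothing is left.  Throughout, $d\ge2$ and
\[
  [n]^d=\{1,\ldots,n\}^d,
  \qquad
  \alpha=\frac{2d}{d+1}.
\]

Har-Peled and Lidick\'y \cite{HarPeledLidicky} proved that
$\tau([n]^2)=\Theta(n^{4/3})$.  Ambrus, Hsu, Peng, and Yan
\cite{AmbrusHsuPengYan} proved $\tau([n]^d)=\Omega(n^\alpha)$ and conjectured
that this order is correct.  After the quadratic upper bounds of
\cite{AmbrusNielsenWilson,DillonVaradarajan}, Yan \cite[Theorem~1]{Yan}
confirmed that
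\[
  \tau([n]^d)=\Theta(n^\alpha).
\]
These results leave open whether $\tau([n]^d)/n^\alpha$ converges, even for
$d=2$, and they do not describe the shape of the layers.

A precise prediction exists in the plane.  Eppstein, Har-Peled, and Nivasch
\cite[Conjecture~1]{EppsteinHarPeledNivasch} conjectured that there is a
constant $c\approx1.6$ with the following property: for every convex region
$K$, bounded or not, the layer of $K\cap n^{-1}\Z^2$ with index $ctn^{4/3}$
converges to the curve obtained from $\partial K$ by running the affine
curve-shortening flow for time $t$.  Rote, R\"uber, and Saghafian
\cite[Theorem~1]{RoteRuberSaghafian} proved this for parabolas with a vertical
axis, and hence for those with a rational axis, with
$c=(\pi^2/(2\zeta(3)))^{1/3}$.  Their proof rests on an explicit periodic
family of lattice polygons.  For independent random points in a bounded convex
region, Dalal \cite{Dalal} found the order of the layer number, and Calder and
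Smart \cite{CalderSmart} proved a limit shape theorem in all dimensions by a
martingale method.

We prove the conjecture in full and extend it to every dimension.  The
\emph{affine normal flow} moves a convex hypersurface inward with normal
velocity $\kappa^{1/(d+1)}$, where $\kappa$ is the Gauss curvature.  For
$d=2$ it is the affine curve-shortening flow.  Let $T_K(x)$ be the time at
which the flow started from $\partial K$ reaches $x$, with $T_K=0$ outside
$K$.  Let $K_t=\{T_K\ge t\}$ be the region at time $t>0$, and let
$T^*(K)=\sup T_K$ be the extinction time.  Section~\ref{sec:preliminaries}
recalls the definition for nonsmooth and unbounded $K$.

\begin{theorem}\label{thm:main}
For every $d\ge2$ there is a constant $0<\gamma_d<\infty$ with the following
property.  Let $L\subset\R^d$ be a lattice of determinant $1$, and let
$K\subset\R^d$ be a convex set that has nonempty interior and contains no
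line.  Then, as $n\to\infty$,
\[
  n^{-\alpha}D(x;K\cap n^{-1}L)\longrightarrow\gamma_d\,T_K(x)
\]
uniformly on compact subsets of $\R^d$.  For every $0<t<T^*(K)$,
\[
  P_{\lfloor\gamma_dtn^\alpha\rfloor}(K\cap n^{-1}L)\longrightarrow K_t.
\]
In the plane, $\gamma_2=(\pi^2/(2\zeta(3)))^{1/3}=1.6012\ldots$.
\end{theorem}

Convergence of sets means that every point of $K_t$ is a limit of points of
the hulls, and that every accumulation point of the hulls lies in $K_t$.  For
bounded $K$ this is Hausdorff convergence.  Taking the maximum over $x$ turns
Yan's estimate into an asymptotic formula.

\begin{theorem}\label{thm:layers}
Every convex body $K\subset\R^d$ satisfies
\[
  \tau(nK\cap\Z^d)=\bigl(\gamma_dT^*(K)+o(1)\bigr)n^{2d/(d+1)}
  \qquad(n\to\infty).
\]
Among convex bodies of a given volume, ellipsoids minimize the coefficient.
The limit
\[
  \lambda_d=\lim_{n\to\infty}\frac{\tau([n]^d)}{n^{2d/(d+1)}}
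  =\gamma_dT^*([0,1]^d)
\]
exists, is positive and finite, and satisfies
$\frac14-o(1)\le\lambda_d\le8\pi e+o(1)$ as $d\to\infty$.
\end{theorem}

For example, the lattice points in a disk of radius $n$ form
$(\frac34\gamma_2+o(1))n^{4/3}$ layers.  The flow started from a quadrant
consists of hyperbolas \cite{EppsteinHarPeledNivasch,LoftinTsui}.  Hence the
$m$th layer of $\{0,1,2,\ldots\}^2$, scaled by $m^{-3/4}$, converges to the
hyperbola $xy=4(3\gamma_2)^{-3/2}$.  In
\cite[Theorem~5]{EppsteinHarPeledNivasch} it was confined, away from the axes,
between two different hyperbolas.  For $d\ge3$ we characterize $\gamma_d$ in
\eqref{eq:gamma} and locate it within a factor of $64$, but we do not find a
closed form.  Our argument gives no rate of convergence.

As in \cite{CalderSmart}, the constant comes from a paraboloid.  We peel a
Haar-random lattice inside it and take $\gamma_d$ to be the essential supremum
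of the lower limit of depth divided by height.  This definition yields two
weak facts.  If $b>\gamma_d$, then almost every lattice has depth less than
$b$ times the height at \emph{some} scale.  If $a<\gamma_d$, then a set of
lattices of positive measure has depth at least $a$ times the height at
\emph{all} large scales.  We show that each fact already implies the
corresponding half of Theorem~\ref{thm:main}.  This dichotomy is modeled on
the homogenization method of Caffarelli, Souganidis, and Wang
\cite{CaffarelliSouganidisWang}.

For the upper bound, we enclose the point set in translates of a smooth
solution of the flow and record where the layers first catch up with each
translate.  The map from translation vectors to contact points is injective
and preserves volume.  At a contact point the lattice is peeled slowly at all
scales, so for a random lattice the contact points have small total volume.
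This step is a discrete form of the parabolic Alexandrov--Bakelman--Pucci
estimate \cite{Tso}.  It is also related to the argument of \cite{Yan}, which
measures the progress of peeling by a volume formed with an auxiliary body.
For the lower bound, mixing shows that a set of lattices of positive measure
can be reached by an arbitrarily small linear perturbation.  In both halves,
monotonicity of peeling absorbs such a perturbation, and so the result holds
for every lattice.  The only earlier result on peeling that we use is
\cite{RoteRuberSaghafian}, and it is needed only to evaluate $\gamma_2$.

\section{Preliminaries and notation}\label{sec:preliminaries}

We write $B$ for the closed Euclidean unit ball, $\omega_d=\Vol(B)$, and
$x=(x',x_d)\in\R^{d-1}\times\R$.  The parameter $n$ is real, and limits in $n$
are checked along arbitrary sequences.

For any $X\subset\R^d$, finite or not, put
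\[
  X_0=X,
  \qquad
  X_{i+1}=X_i\setminus\ext(\conv X_i),
  \qquad
  P_i(X)=\conv X_i.
\]
Thus $x\in P_m(X)$ if and only if $D(x;X)>m$.  A point $x\in X_i$ belongs to
$X_{i+1}$ exactly when $x\in\conv(X_i\setminus\{x\})$.  It follows that
peeling commutes with invertible affine maps, and that
\[
  X\subset Y\ \Longrightarrow\ X_i\subset Y_i,
  \qquad
  (X_i)_j=X_{i+j},
  \qquad
  X\cap P_i(X)=X_i.
\]
We use these properties without comment.

A \emph{smooth body} is a convex body whose boundary is $C^\infty$ and has
positive Gauss curvature.  The following result is proved in \cite{Andrews96}.

\begin{proposition}[Andrews]\label{prop:flow}
For every smooth body $\Omega$ there is a unique smooth family of smooth
bodies $\Omega_t$, $0\le t<T^*(\Omega)<\infty$, with $\Omega_0=\Omega$, whose
boundaries move with inward normal velocity $\kappa^{1/(d+1)}$ and which
shrink to a point as $t\to T^*(\Omega)$.
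\end{proposition}

Put $T_\Omega(x)=\sup(\{0\}\cup\{t:x\in\Omega_t\})$.  This function is
continuous on $\R^d$.  We call $y$ \emph{regular} if
$0<T_\Omega(y)<T^*(\Omega)$.  Almost every point of $\Omega$ is regular, and
$T_\Omega$ is smooth near regular points.  The flow is affinely equivariant.
It also obeys the comparison principle: a compact solution that starts inside
another complete smooth convex solution stays inside it.

For a convex set $K$ with nonempty interior, define
\[
  T_K=\sup\{T_\Omega:\Omega\subset\inte K\text{ a smooth body}\}.
\]
This is the increasing limit along any exhaustion of $\inte K$ by smooth
bodies, which is the usual definition of the flow
\cite{Andrews00,LoftinTsui}.  It agrees with the previous definition when $K$
is a smooth body.  The function $T_K$ increases with $K$, and for invertible
affine $F$ we have
\begin{equation}\label{eq:affine}
  T_{FK}(Fx)=|\det F|^{2/(d+1)}T_K(x),
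  \qquad
  T_B(x)=\frac{1-|x|^\alpha}{\alpha}\quad(x\in B).
\end{equation}

The local model for a smooth body is a paraboloid.  Set
\[
  \phi(x)=x_d-\tfrac12|x'|^2,
  \qquad
  \Pi_r=\{\phi\ge-r\},
  \qquad
  \Delta_s=\diag(\sqrt s,\ldots,\sqrt s,s).
\]
Then $\Delta_s\Pi_r=\Pi_{sr}$.  For every regular point $y$ of $\Omega$ there
is $A_y\in\SL_d(\R)$ such that
\begin{equation}\label{eq:taylor}
  \frac{T_\Omega(y+A_y\Delta_sx)-T_\Omega(y)}{s}\longrightarrow\phi(x)
  \qquad(s\to0),
\end{equation}
uniformly for bounded $x$ and for $y$ in a compact set of regular points.
Indeed, take a positively oriented orthonormal basis $p_1,\ldots,p_d$
consisting of principal directions of the level surface at $y$ followed by its
inner normal.  Let $k_i$ be the principal curvatures and $v=\kappa^{1/(d+1)}$.
Put $A_ye_i=(v/k_i)^{1/2}p_i$ for $i<d$, and $A_ye_d=vp_d$.  The determinant
is $v^{(d+1)/2}\kappa^{-1/2}=1$.  Since $\nabla T_\Omega(y)=p_d/v$ and the
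tangential Hessian of $T_\Omega$ is $-\diag(k_i)/v$, Taylor's formula gives
\eqref{eq:taylor}.

\begin{lemma}[Arrival times]\label{lem:arrival}
Let $K$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item[(a)] $T_K$ is finite and continuous on $\R^d$.
\item[(b)] If $0<t<T^*(K)$, then $K_t$ is the closure of $\{T_K>t\}$.
\item[(c)] $T_{\Pi_0}=\phi$ on $\Pi_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the positive orthant let
$u(x)=\frac{d+1}2d^{-1/(d+1)}(x_1\cdots x_d)^{2/(d+1)}$.  At $(1,\ldots,1)$
the principal curvatures of its level surface equal $d^{-1/2}$, and
$|\nabla u|\,\kappa^{1/(d+1)}=1$.  By equivariance under diagonal maps, the
level surfaces of $u$ move by the flow.  Comparison gives
\begin{equation}\label{eq:orthant}
  T_{[0,\infty)^d}\le u.
\end{equation}
Since $K$ contains no line, the linear functionals that are bounded below on
$K$ span the dual space.  Hence every $x_0\in\partial K$ lies on the boundary
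of an affine image of the orthant that contains $K$.  Thus $T_K$ is finite and
tends to $0$ at $x_0$.  Next, $(1-\eps)K+\eps w\subset K$ for $w\in K$, so
\[
  T_K((1-\eps)x+\eps w)\ge(1-\eps)^\alpha T_K(x).
\]
This shows that $\log T_K$ is locally Lipschitz in $\inte K$, and proves (a).
By Dini's theorem, the convergence $T_\Omega\to T_K$ along an exhaustion is
locally uniform.

For (b), let $x\in K_t$, and choose a ball $w+\rho B$ on which $T_K>t$.  For
each $0<\eps<t$, some smooth body $\Omega\subset\inte K$ has
$\Omega_{t-\eps}\supset\{x\}\cup(w+\rho B)$.  If $0<\sigma<1$, then
$\Omega_{t-\eps}$ contains the ball of radius $\sigma\rho$ about
$x+\sigma(w-x)$.  At the center of this ball,
$T_K\ge t-\eps+(\sigma\rho)^\alpha/\alpha$.  Let $\eps\to0$ and then
$\sigma\to0$.

For (c), the level surfaces of $\phi$ move by the flow, so
$T_{\Pi_0}\le\phi$.  The ellipsoid $E=Re_d+\Delta_RB$ lies in $\Pi_0$, and for
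$x\in\inte\Pi_0$ and large $R$, \eqref{eq:affine} gives
\[
  T_E(x)=\frac R\alpha\Bigl(1-\bigl(1-2\phi(x)/R+x_d^2/R^2\bigr)^{\alpha/2}
  \Bigr).
\]
This tends to $\phi(x)$ as $R\to\infty$.
\end{proof}

Let $\cL=\SL_d(\R)/\SL_d(\Z)$ be the space of lattices of determinant $1$, and
let $\mu$ be its $\SL_d(\R)$-invariant probability measure.  Nonempty open
sets have positive measure.  Write $\cov(L)$ for the covering radius of $L$.
We need two classical results, from \cite{Siegel} and \cite{HoweMoore}.

\begin{proposition}[Siegel]\label{prop:siegel}
For every Borel set $E\subset\R^d$, the $\mu$-average number of nonzero
lattice points in $E$ is $\Vol(E)$.
\end{proposition}

\begin{proposition}[Howe--Moore]\label{prop:mixing}
For Borel sets $U,G\subset\cL$, we have $\mu(gU\cap G)\to\mu(U)\mu(G)$ as $g$
leaves every compact subset of $\SL_d(\R)$.
\end{proposition}

A relation $x\in P_m(X)$ is always witnessed by a finite subset of $X$.
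Consequently, all sets and functions of lattices considered below are Borel.

\section{Paraboloids and contact points}\label{sec:lemmas}

Define
\begin{equation}\label{eq:gamma}
  \psi(L)=\liminf_{r\to\infty}\frac{D(0;L\cap\Pi_r)}r,
  \qquad
  \gamma=\gamma_d=\esssup_{L\in\cL}\psi(L).
\end{equation}
For now $\gamma\in[0,\infty]$; Proposition~\ref{prop:constant} will show that
it is positive and finite.  The matrix $g_n=n^{-1}\Delta_{n^\alpha}$ belongs
to $\SL_d(\R)$ and leaves every compact set as $n\to\infty$.  Applying
$\Delta_{n^\alpha}$ gives
\begin{equation}\label{eq:scaling}
  D(0;n^{-1}L\cap\Pi_1)=D(0;g_nL\cap\Pi_{n^\alpha}).
\end{equation}

The next two lemmas let us discard distant parts of a convex set.  They will
be combined with the following fact.  If $r,R>0$ and $0<\theta<1$, then
$\theta\Pi_r\subset\inte\Pi_r$, and
\begin{equation}\label{eq:room}
  \bigl(\theta\Pi_r\cap\{x_d=M\}\bigr)+RB\subset\inte\Pi_r
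  \qquad\text{for all large }M.
\end{equation}
Indeed, $\phi\ge(1-\theta)M-O(\sqrt M)$ on the set on the left.

\begin{lemma}[Truncation]\label{lem:truncation}
Let $C$ be convex, let $H$ be a closed half-space, and let $X\subset C$ and
$Y\supset X\cap H$.  If $C\cap\partial H\subset P_m(Y)$, then
\[
  H\cap P_i(X)\subset P_i(Y)
  \qquad(0\le i\le m).
\]
\end{lemma}

\begin{proof}
Suppose that $x\in\inte H$ is a convex combination of points $z_k\in C$.
Replace each $z_k\notin H$ by the point where the segment $[x,z_k]$ meets
$\partial H$.  The new points lie in $C\cap\partial H\subset P_m(Y)$.  Since
each vector $z_k-x$ has only been multiplied by a positive number, $x$ is
still in the convex hull.  It therefore suffices to prove
$X_i\cap H\subset Y_i$ for $i\le m$.

This holds for $i=0$.  Assume it for some $i<m$, and let
$x\in X_{i+1}\cap H$, so that $x\in Y_i$.  If $x\in\partial H$, then
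$x\in Y\cap P_m(Y)=Y_m\subset Y_{i+1}$.  Otherwise, write $x$ as a convex
combination of points of $X_i\setminus\{x\}$ and make the replacement above.
This expresses $x$ as a convex combination of points of
$P_i(Y)\setminus\{x\}$.  Hence $x\in Y_{i+1}$.
\end{proof}

The use of Minkowski's theorem in the next lemma is standard in the study of
integer hulls; compare \cite{BaranyLarman}.

\begin{lemma}[Depth in a ball]\label{lem:ball}
There is $c_d>0$ such that, whenever $L\in\cL$, $p\in\R^d$, $R\ge4\cov(L)$,
and $0\le m\le c_dR^\alpha$, we have $p\in P_m(L\cap(p+RB))$.
\end{lemma}

\begin{proof}
Put $\sigma=(4^dR/\omega_{d-1})^{2/(d+1)}$, and choose $c_d$ so that
$m\le c_dR^\alpha$ means $m\sigma\le3R^2/4$.  Let $X=L\cap(p+RB)$.  We claim
that $L\cap(p+\frac R2B)\subset X_m$.  We may assume $m\ge1$, so that
$\sigma\le R^2$.  For $x\in X$, consider a cylinder centered at $0$, of radius
$\sqrt\sigma/2$ and half-height $\sigma/(4R)$, whose axis contains $x-p$.  Its
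volume is $2^d$, so by Minkowski's theorem it contains some
$w\in L\setminus\{0\}$.  Then
\[
  |x\pm w-p|^2\le|x-p|^2+\sigma,
\]
and $x$ is the midpoint of $x+w$ and $x-w$.  By induction, $X_i$ contains all
$x\in L$ with $|x-p|^2\le R^2-i\sigma$, which proves the claim.

Every closed half-space containing $p$ contains a ball of radius $R/4$ inside
$p+\frac R2B$, and hence a point of $X_m$.  Thus $p\in P_m(X)$.
\end{proof}

Now fix a smooth body $\Omega$, a lattice $\Lambda$, and a time step
$\delta>0$.  A regular point $y$, with $t=T_\Omega(y)$, is called \emph{slow}
if
\begin{equation}\label{eq:slow}
  0\in\bigl(\Lambda\cap(\Omega_{t-j\delta}-y)\bigr)_j
  \qquad\text{for every integer }1\le j\le t/\delta.
\end{equation}
Let $S(\Lambda,\delta)$ be the set of slow points.

\begin{lemma}[Volume of contact points]\label{lem:contact}
Let $X\subset\Lambda$ be finite, and let $m\ge1$ satisfy
$m\delta<T^*(\Omega)$.  Then the set
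\[
  W=\{z\in\R^d:X\subset\Omega+z,\ X_m\not\subset\Omega_{m\delta}+z\}
\]
satisfies $\Vol(W)\le\Vol(S(\Lambda,\delta))$.
\end{lemma}

\begin{proof}
For $z\in W$, let $i\in\{1,\ldots,m\}$ be the first index with
$X_i\not\subset\Omega_{i\delta}+z$.  Choose $x=x(z)\in X_i$ minimizing
$T_\Omega(x-z)$, with ties broken by a fixed ordering of $X$.  Put $y=x-z$ and
$t=T_\Omega(y)$.  Since $X_i\subset X_{i-1}\subset\Omega_{(i-1)\delta}+z$, we
have
\begin{equation}\label{eq:contact}
  (i-1)\delta\le t<i\delta,
  \qquad
  y\in\partial\Omega_t,
  \qquad
  X_i-z\subset\Omega_t.
\end{equation}

If $1\le j\le t/\delta$, then $j<i$, and the choice of $i$ gives
\[
  X_{i-j}\subset\Omega_{(i-j)\delta}+z\subset\Omega_{t-j\delta}+z.
\]
Hence $X_{i-j}-x\subset\Lambda\cap(\Omega_{t-j\delta}-y)$.  As
$x\in(X_{i-j})_j$, condition \eqref{eq:slow} holds.  Thus
$y\in S(\Lambda,\delta)\cup\partial\Omega$.

We next show that $y$ determines $z$.  It determines $t$, hence $i$, and also
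the outer normal $\xi$ of $\Omega_t$ at $y$.  By \eqref{eq:contact} and the
strict convexity of $\Omega_t$, the point $x$ is the unique maximizer of
$\langle\xi,\cdot\rangle$ on $X_i$.  So $y$ determines $x$ and $z=x-y$.

Partition $W$ into the finitely many Borel sets $W_x=\{z:x(z)=x\}$.  We have
shown that the sets $x-W_x$ are pairwise disjoint subsets of
$S(\Lambda,\delta)\cup\partial\Omega$.  Adding their volumes proves the lemma.
\end{proof}

\section{The upper bound}\label{sec:upper}

In this section we assume $\gamma<\infty$ and fix a smooth body $\Omega$.

\begin{lemma}[Slow points are rare]\label{lem:rare}
Let $b>\gamma$ and $\delta_n=1/(bn^\alpha)$.  Then
\[
  \int_{\cL}\Vol\bigl(S(n^{-1}L,\delta_n)\bigr)\,d\mu(L)\longrightarrow0.
\]
\end{lemma}

\begin{proof}
By Fubini's theorem and dominated convergence, it is enough to fix a regular
point $y$ and show that $\mu\{L:y\in S(n^{-1}L,\delta_n)\}\to0$.  Put
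$t=T_\Omega(y)$.  Choose $0<\theta<\theta_1<1$ with
$b_1=b\theta^\alpha>\gamma$, and set
\[
  F_n=\theta\Delta_{(n/\theta)^\alpha}A_y^{-1},
  \qquad
  C_{n,j}=F_n(\Omega_{t-j\delta_n}-y).
\]
The matrix $n^{-1}F_n=g_{n/\theta}A_y^{-1}$ has determinant $1$, so it
preserves $\mu$.  The measure in question therefore equals
\begin{equation}\label{eq:event}
  \mu\{L:0\in(L\cap C_{n,j})_j\text{ for all }1\le j\le t/\delta_n\}.
\end{equation}
Almost every $L$ satisfies $\psi(L)<b_1$.  By dominated convergence again, it
suffices to show that each such $L$ lies outside the set in \eqref{eq:event}
for all large $n$.

Since $\psi(L)<b_1$ and $D(0;L\cap\Pi_r)$ is nondecreasing in $r$, there is an
integer $j\ge1$ with
\begin{equation}\label{eq:fast}
  0\notin P_j(L\cap\Pi_r),
  \qquad r=j/b_1.
\end{equation}
Choose $R\ge4\cov(L)$ with $c_dR^\alpha\ge j$.  Then choose $M>0$ so that
\eqref{eq:room} holds with $\theta_1$ in place of $\theta$, and put
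$H=\{x_d\le M\}$.  By Lemma~\ref{lem:ball},
\[
  \theta_1\Pi_r\cap\partial H\subset P_j(L\cap\Pi_r).
\]

With $s=(n/\theta)^{-\alpha}$ we have $j\delta_n=rs$.  So, for large $n$, a
point $\theta x$ belongs to $C_{n,j}$ exactly when
\[
  \frac{T_\Omega(y+A_y\Delta_sx)-t}{s}\ge-r.
\]
The compact set $H\cap\partial(\theta_1\Pi_r)$ is disjoint from $\theta\Pi_r$.
By \eqref{eq:taylor}, it is disjoint from $C_{n,j}$ for large $n$.  Since
$C_{n,j}\cap H$ is convex and contains $0$, it follows that
$C_{n,j}\cap H\subset\theta_1\Pi_r$.  Lemma~\ref{lem:truncation} now applies
with $C=C_{n,j}$, $X=L\cap C_{n,j}$, and $Y=L\cap\Pi_r$.  Together with
\eqref{eq:fast}, it gives $0\notin P_j(L\cap C_{n,j})$ for all large $n$, as
required.
\end{proof}

\begin{theorem}\label{thm:upper}
For every $L\in\cL$ and every compact set $K\subset\inte\Omega$,
\[
  n^{-\alpha}D(x;K\cap n^{-1}L)\le\gamma T_\Omega(x)+o(1)
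\]
uniformly in $x\in\R^d$.
\end{theorem}

\begin{proof}
Fix $b>\gamma$, and let $\delta_n$ be as in Lemma~\ref{lem:rare}.  Every
neighborhood of $L$ has positive measure, so that lemma provides
$h_n\in\SL_d(\R)$ with
\[
  h_n\to I,
  \qquad
  \Vol\bigl(S(n^{-1}h_nL,\delta_n)\bigr)\to0.
\]
Choose $\eta>0$ such that $h_nK+2\eta B\subset\Omega$ for large $n$, and write
$X=K\cap n^{-1}L$.

Fix $0<t<T^*(\Omega)$ and put $m=\lceil t/\delta_n\rceil$.  Apply
Lemma~\ref{lem:contact} to $h_nX\subset n^{-1}h_nL$.  It shows that
$h_nX_m\subset\Omega_t+z$ for all $z\in2\eta B$ outside a set of volume
$o(1)$.  The set of $z$ satisfying this inclusion is convex.  If it omitted a
point of $\eta B$, it would omit a cap of $2\eta B$ whose volume is bounded
below.  Hence, for large $n$,
\[
  h_nX_m+\eta B\subset\Omega_t.
\]
Since $h_n\to I$, this implies $P_m(X)\subset\Omega_t$ for large $n$.  Because
$\eta$ does not depend on $t$, it also implies $X_m=\varnothing$ if $t$ is so
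close to $T^*(\Omega)$ that $\Omega_t$ has diameter less than $\eta$.

Thus, for large $n$, we have $D(x;X)\le\lceil btn^\alpha\rceil$ whenever
$T_\Omega(x)<t$, and $D(x;X)\le\lceil bT^*(\Omega)n^\alpha\rceil$ for all $x$.
Apply this to a fine finite set of times $t$, and let $b\to\gamma$.
\end{proof}

\section{The lower bound}\label{sec:lower}

We first pass from a set of lattices of positive measure to all lattices, and
from the paraboloid to a bounded part of it.

\begin{lemma}[A bounded cap]\label{lem:cap}
For every $0<a<\gamma$ there is a compact set $Z\subset\inte\Pi_1$ such that
every $L\in\cL$ satisfies
\[
  D(0;Z\cap n^{-1}L)>an^\alpha
  \qquad\text{for all large }n.
\]
\end{lemma}

\begin{proof}
Choose $a_1<\gamma$ and $0<\theta<1$ with $a_1\theta^\alpha>a$.  By
\eqref{eq:gamma}, for some $r_1$ the set
\[
  G=\{L'\in\cL:D(0;L'\cap\Pi_r)\ge a_1r\text{ for all }r\ge r_1\}
\]
has positive measure.  Choose $R$ with $c_dR^\alpha\ge a$.  Then choose $M>0$
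so that \eqref{eq:room} holds with $r=1$, and put $H=\{x_d\le M\}$.  The set
\[
  Z_0=(\theta\Pi_1\cap H)\cup\bigl((\theta\Pi_1\cap\partial H)+RB\bigr)
\]
is a compact subset of $\inte\Pi_1$.  Let $Z\subset\inte\Pi_1$ be a compact
neighborhood of $Z_0$.

Fix $L\in\cL$.  By Proposition~\ref{prop:mixing}, every neighborhood $U$ of
$L$ satisfies $g_{\theta n}U\cap G\ne\varnothing$ for large $n$.  Hence there
are $h_n\to I$ in $\SL_d(\R)$ with $g_{\theta n}h_nL\in G$ for large $n$.  Put
$\Lambda=n^{-1}h_nL$ and $m=\lfloor an^\alpha\rfloor$.  By \eqref{eq:scaling},
\[
  D(0;\Lambda\cap\theta\Pi_1)
  =D\bigl(0;g_{\theta n}h_nL\cap\Pi_{(\theta n)^\alpha}\bigr)
  \ge a_1(\theta n)^\alpha>m.
\]
The covering radii of the lattices $h_nL$ are bounded, and
$m\le c_d(nR)^\alpha$.  Lemma~\ref{lem:ball}, rescaled by $1/n$, therefore
gives $\theta\Pi_1\cap\partial H\subset P_m(\Lambda\cap Z_0)$ for large $n$.
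By Lemma~\ref{lem:truncation}, $0\in P_m(\Lambda\cap Z_0)$.  Finally,
$h_n^{-1}Z_0\subset Z$ for large $n$, so $0\in P_m(Z\cap n^{-1}L)$.
\end{proof}

\begin{theorem}\label{thm:lower}
For every smooth body $\Omega$, every $L\in\cL$, and every $0<a<\gamma$,
\[
  n^{-\alpha}D(x;\Omega\cap n^{-1}L)\ge aT_\Omega(x)-o(1)
\]
uniformly in $x\in\R^d$.
\end{theorem}

\begin{proof}
Write $\Lambda=n^{-1}L$, and let $Z$ be given by Lemma~\ref{lem:cap}.  Fix
$0<t_0<t_1<T^*(\Omega)$ and put $s=(t_1-t_0)/k$, where $k$ is a large integer
independent of $n$.  Since $\min_Z\phi>-1$, by \eqref{eq:taylor} we may choose
$k$ so that
\begin{equation}\label{eq:inscribed}
  y+A_y\Delta_sZ\subset\inte\Omega_t
  \qquad(t_0\le t\le t_1-s,\ y\in\partial\Omega_{t+s}).
\end{equation}

Fix such $t$ and $y$, and put $F=A_y\Delta_s$ and
$m=\lfloor asn^\alpha\rfloor$.  By \eqref{eq:inscribed}, $y$ has an open
neighborhood $U_y$ such that $x+FZ\subset\Omega_t$ for all $x\in U_y$.  The
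lattice $L_y=s^{1/\alpha}F^{-1}L$ has determinant $1$, and
$F^{-1}\Lambda=(ns^{1/\alpha})^{-1}L_y$.  For large $n$, Lemma~\ref{lem:cap}
shows that every $x\in\Lambda\cap U_y$ satisfies
\[
  D(x;\Lambda\cap\Omega_t)
  \ge D(0;\Lambda\cap FZ)
  =D(0;Z\cap F^{-1}\Lambda)>m.
\]
Finitely many sets $U_y$ cover $\partial\Omega_{t+s}$.  For large $n$, the
convex hull of the points of $\Lambda$ in their union contains $\Omega_{t+s}$.
Consequently,
\[
  \Omega_{t+s}\subset P_m(\Lambda\cap\Omega_t),
  \qquad
  \Lambda\cap\Omega_{t+s}\subset(\Lambda\cap\Omega_t)_m.
\]
Applying this for $t=t_0,t_0+s,\ldots,t_1-s$ gives
$\Omega_{t_1}\subset P_{km}(\Lambda\cap\Omega)$.  Thus
$n^{-\alpha}D(x;\Lambda\cap\Omega)\ge a(t_1-t_0)-o(1)$ uniformly on
$\Omega_{t_1}$.  Take $t_0$ small and let $t_1$ range over a fine finite set
of times.
\end{proof}

\section{The constant and the limit shape}\label{sec:proofs}

Let
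\[
  \nu=\Vol(\Pi_1\cap\{x_d\le0\})=\frac{2^{(d+1)/2}\omega_{d-1}}{d+1}.
\]

\begin{proposition}[Bounds for the constant]\label{prop:constant}
For every $d\ge2$,
\[
  (2^{1-d}\nu)^{2/(d+1)}\le\gamma_d\le(4^d\nu)^{2/(d+1)}.
\]
\end{proposition}

\begin{proof}
Put $r_0=(2^{d-1}/\nu)^{2/(d+1)}$, and let $x\in L\in\cL$.  The symmetric
convex body
\[
  \{w:|w_d-\langle x',w'\rangle|+\tfrac12|w'|^2\le r_0\}
\]
has volume $2\nu r_0^{(d+1)/2}=2^d$, so it contains some
$w\in L\setminus\{0\}$.  This vector satisfies $\phi(x\pm w)\ge\phi(x)-r_0$.
By induction, $L\cap\Pi_{r-ir_0}\subset(L\cap\Pi_r)_i$.  Hence
$\psi(L)\ge1/r_0$ for every $L$, which is the lower bound.

Suppose that the upper bound fails.  Then there is $b$ with
\[
  (2^d\nu)^{2/(d+1)}<b<2^{-\alpha}\gamma.
\]
Take $\Omega=B$ and $\delta_n=1/(bn^\alpha)$, and write
$S_n(L)=S(n^{-1}L,\delta_n)$.  Let $m$ be the largest integer with
$m\delta_n<T^*(B)=1/\alpha$.  Fix $L$ and put $X=\frac12B\cap n^{-1}L$.  Since
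$T^*(\frac12B)=2^{-\alpha}/\alpha$, Theorem~\ref{thm:lower} with
$2^\alpha b<a<\gamma$ shows that $X_m\ne\varnothing$ for large $n$.  Every
$z\in\frac12B$ satisfies $X\subset B+z$, whereas those $z$ with
$X_m\subset\Omega_{m\delta_n}+z$ have total volume at most
$\Vol(\Omega_{m\delta_n})=o(1)$.  Lemma~\ref{lem:contact} and Fatou's lemma
give
\begin{equation}\label{eq:many}
  \liminf_{n\to\infty}\int\Vol(S_n(L))\,d\mu(L)\ge2^{-d}\omega_d.
\end{equation}

On the other hand, fix $y$ with $0<|y|<1$, and put $t=T_B(y)$.  If $n$ is
large and $y\in S_n(L)$, then \eqref{eq:slow} with $j=1$ forces a nonzero
point of $n^{-1}L$ to lie in the cap
\[
  \{w\in\Omega_{t-\delta_n}-y:\langle w,y\rangle\ge0\}.
\]
This cap has height $(1+o(1))\delta_n|y|^{-(d-1)/(d+1)}$ and is cut from a
ball of radius $|y|+o(1)$.  Its volume is therefore
\[
  (\nu+o(1))\delta_n^{(d+1)/2}=(\nu+o(1))b^{-(d+1)/2}n^{-d}.
\]
Proposition~\ref{prop:siegel} gives
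$\limsup_n\mu\{L:y\in S_n(L)\}\le\nu b^{-(d+1)/2}<2^{-d}$.  Integrating over
$y\in B$ contradicts \eqref{eq:many}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:constant}, $0<\gamma<\infty$.  Write
$X=K\cap n^{-1}L$.  Applying Theorem~\ref{thm:lower} along an exhaustion of
$\inte K$ and letting $a\to\gamma$ gives
$n^{-\alpha}D(x;X)\ge\gamma T_K(x)-o(1)$, locally uniformly.  For the reverse
inequality we may assume that $K$ is closed.  Fix $o\in\inte K$.

Suppose first that $K$ is bounded.  Let $K'=o+(1+\eps)(K-o)$, and choose a
smooth body $\Omega\subset\inte K'$ with $K\subset\inte\Omega$.
Theorem~\ref{thm:upper} gives $n^{-\alpha}D(x;X)\le\gamma T_{K'}(x)+o(1)$.  By
\eqref{eq:affine} and Lemma~\ref{lem:arrival}(a), $T_{K'}\to T_K$ uniformly as
$\eps\to0$.  This proves the convergence of depths for bounded sets.

Now let $K$ be unbounded, and let $v\ne0$ be a direction of recession.  Since
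$K$ contains no line, there is a nonconstant affine function $\ell\ge0$ on $K$
for which every set $K\cap\{\ell\le M\}$ is compact.  For small $\eps>0$, put
\[
  Fx=(1-\eps)x+\eps(o+\ell(x)v),
  \qquad
  K'=F^{-1}K.
\]
Then $K\subset\inte K'$, and $T_{K'}\to T_K$ locally uniformly as $\eps\to0$.
For $x\in K$, the inclusion $(1-\eps)x+\eps K\subset K$ gives
\[
  |\det F|^{2/(d+1)}T_{K'}(x)=T_K(Fx)\ge\eps^\alpha T_K(o+\ell(x)v).
\]
The right side tends to infinity with $\ell(x)$, because $K$ contains an
ellipsoid centered at $o+Mv$ whose volume tends to infinity with $M$.

Fix a compact set $E$ and a number $t>\max_ET_{K'}$.  Choose $M$ so large that
$H=\{\ell\le M\}$ contains $E$ and $T_{K'}>t$ on $K\cap\partial H$.  Choose a
smooth body $\Omega\subset\inte K'$ containing $K\cap H$, with $T_\Omega>t$ on
$K\cap\partial H$.  Put $Y=\Omega\cap n^{-1}L$ and
$m=\lfloor\gamma tn^\alpha\rfloor$.  By the bounded case, for large $n$ the
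hull $P_m(Y)$ contains $K\cap\partial H$ and is disjoint from $E$.
Lemma~\ref{lem:truncation} then gives, uniformly for $x\in E$,
\[
  D(x;X)\le D(x;Y)\le(\gamma T_{K'}(x)+o(1))n^\alpha.
\]
Letting $\eps\to0$ proves the convergence of depths in general.

For $0<t<T^*(K)$, it follows that the hull
$P_{\lfloor\gamma tn^\alpha\rfloor}(X)$ eventually contains any given point of
$\{T_K>t\}$ and avoids any given compact subset of $\{T_K<t\}$.  By
Lemma~\ref{lem:arrival}(b), the hulls converge to $K_t$.

Finally, let $d=2$ and $c=(\pi^2/(2\zeta(3)))^{1/3}$.  By
\cite[Theorem~1]{RoteRuberSaghafian}, the vertical distance between the
boundary of $P_{\lfloor cn^{4/3}\rfloor}(\Pi_0\cap n^{-1}\Z^2)$ and the
parabola $\{\phi=1\}$ tends to $0$.  By what we have proved and
Lemma~\ref{lem:arrival}(c), these hulls converge to $\{\phi\ge c/\gamma_2\}$.
Hence $\gamma_2=c$.
\end{proof}

If a convex set with nonempty interior contains a line, then each interior
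point is the center of inscribed ellipsoids of arbitrarily large volume.  By
Theorem~\ref{thm:lower}, its depth divided by $n^\alpha$ tends to infinity.
Thus the layers do not move on the time scale $n^\alpha$, and neither does the
flow.  This covers the remaining regions allowed in
\cite[Conjecture~1]{EppsteinHarPeledNivasch}.

\begin{proof}[Proof of Theorem~\ref{thm:layers}]
The first assertion follows from Theorem~\ref{thm:main} by maximizing over
$x\in K$.  The set $[n]^d$ is a translate of $(n-1)[0,1]^d\cap\Z^d$, so
$\lambda_d$ exists and equals $\gamma_dT^*([0,1]^d)$.

For a smooth body $\Omega$, the affine isoperimetric inequality (see
\cite{Andrews96}) gives
\[
  -\frac{d}{dt}\Vol(\Omega_t)
  =\int_{\partial\Omega_t}\kappa^{1/(d+1)}
  \le d\,\omega_d^{2/(d+1)}\Vol(\Omega_t)^{(d-1)/(d+1)}.
\]
Integrating and passing to the limit along an exhaustion, we obtain
\[
  T^*(K)\ge\alpha^{-1}\bigl(\Vol(K)/\omega_d\bigr)^{2/(d+1)}.
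\]
By \eqref{eq:affine}, ellipsoids attain equality.

Every point of $[0,1]^d$ is mapped into $[0,\frac12]^d$ by a symmetry of the
cube.  Combining \eqref{eq:orthant} with the last inequality therefore gives
\[
  \alpha^{-1}\omega_d^{-2/(d+1)}
  \le T^*([0,1]^d)
  \le\frac{d+1}2\,d^{-1/(d+1)}2^{-\alpha}.
\]
By Stirling's formula, $\omega_d^{2/(d+1)}\sim2\pi e/d$ and
$\nu^{2/(d+1)}\sim4\pi e/d$ as $d\to\infty$.  Up to factors $1+o(1)$, the
extinction time of the cube thus lies between $d/(4\pi e)$ and $d/8$, and by
Proposition~\ref{prop:constant} the constant $\gamma_d$ lies between $\pi e/d$
and $64\pi e/d$.  Multiplying these bounds gives
$\frac14-o(1)\le\lambda_d\le8\pi e+o(1)$.
\end{proof}

\end{document}
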